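\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Cliff}{Cliff}

\begin{document}

\title{Betti numbers of toric surfaces and of the curves on them}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, in characteristic zero, the conjecture of Castryck, Cools, Demeyer and Lemmens that expresses the length of the linear strand of a projective toric surface through the lattice width of its polygon (Theorem~\ref{main1}). We also prove Green's conjecture for every smooth curve on an arbitrary toric surface (Theorem~\ref{main2}). For the first result we discard all but three of the boundary points of a hyperplane section, which turns the syzygies in question into syzygies of a reducible canonical curve. Both results are then reduced to an inequality for mixed areas of lattice polygons.
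\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta\subset\RR^2$ be a two-dimensional convex lattice polygon with $N$ lattice points. We work over $\CC$. The \emph{toric ring} of $\Delta$ is
\[
\CC[\Delta]=\CC[x^iy^jt\mid (i,j)\in\Delta\cap\ZZ^2].
\]
It is a normal domain of dimension three and a quotient of the standard graded polynomial ring in $N$ variables. We write $\beta_{p,j}(\CC[\Delta])$ for its graded Betti numbers over that polynomial ring. The numbers $\beta_{p,p+1}$ with $p\geq1$ form the \emph{linear strand}. Once one of them vanishes, so do all later ones, and we let $\ell(\Delta)$ be the largest $p$ with $\beta_{p,p+1}(\CC[\Delta])\neq0$.

The \emph{lattice width} $w$ of $\Delta$ is the minimum of $\max_\Delta\varphi-\min_\Delta\varphi$ over the nonzero integral linear forms $\varphi$. We use $\cong$ for equivalence under affine automorphisms of $\ZZ^2$, and we set
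\[
\Sigma=\conv\{(0,0),(1,0),(0,1)\},\qquad
\Upsilon_d=\conv\{(-1,-1),(d,0),(0,d)\},
\]
and $\Upsilon=\Upsilon_1$. The linear strands of $\Sigma$ and $\Upsilon$ are zero. For all other polygons, Castryck, Cools, Demeyer and Lemmens \cite{CCDL1} conjectured that
\begin{equation}\tag{\dag}\label{conj}
\ell(\Delta)=
\begin{cases}
N-w-1, & \text{if $\Delta\cong d\Sigma$ or $\Upsilon_d$ for some $d\geq2$, or $\Delta\cong2\Upsilon$},\\
N-w-2, & \text{otherwise.}
\end{cases}
\end{equation}

They proved that $\ell(\Delta)$ is at least the predicted value, and with the help of a computer they obtained equality for $N\leq32$ and for $w\leq6$. The effective gonality theorem of Niu and Park \cite{NP} applies when the number of boundary lattice points exceeds roughly $w$. Other vanishing theorems for the end of the linear strand, under positivity hypotheses, can be found in \cite{Du} and the references there. However, a polygon of arbitrarily large width may have only three boundary lattice points. A hyperplane section of the surface is then a curve of genus $g$ and degree only $2g+1$.

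A closely related problem is Green's conjecture \cite{Gr}. For a smooth curve $C$ of genus $g\geq4$, it asserts that the Koszul cohomology group $K_{p,1}(C,K_C)$ vanishes for $p\geq g-\Cliff(C)-1$. Building on Voisin's work, Aprodu and Farkas \cite{AF} proved it for all smooth curves on K3 surfaces. Lelli-Chiesa \cite{LC} proved it, under mild hypotheses, on rational surfaces with an anticanonical pencil, and this yields further cases of \eqref{conj}; see \cite{CCDL2}. Many toric surfaces carry no such pencil. On arbitrary toric surfaces, the conjecture was established in \cite{CCDL2} for curves of genus at most $32$ or of Clifford index at most $6$.

In this paper we prove \eqref{conj} for all polygons, and Green's conjecture for all smooth curves on toric surfaces. These are Theorems~\ref{main1} and~\ref{main2}. We use the small cases treated in \cite{CCDL1,CCDL2}, and no further computation is needed.

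Our plan loosely resembles the induced-subgraph approach of Wang and Lu \cite{WL}. They carry a Betti number of a normal edge ring to a smaller configuration, where it lies at the end of the resolution. There they read it off from the canonical module, which is spanned by the interior monomials. We pass to a hyperplane section $C$ and discard its boundary points one at a time. This keeps a syzygy at the same distance from the end of the resolution. When three boundary points are left, the linear system is spanned by the interior monomials and two further sections. It is the canonical system of the union of $C$ with a trisecant line.

To this reducible curve we apply the method of Aprodu \cite{Ap05}, which consists in adding general nodes until the theorem of Hirschowitz--Ramanan and Voisin becomes available. The outcome is a vanishing criterion in terms of the pencils on $C$ that have the three points in one fibre. Example~\ref{ex1} shows that two points would not suffice. A tangent space estimate then confines a possible failure of the criterion to pencils of degree at most $2w-3$. Such pencils extend to the surface by Bogomolov's theorem, and we rule them out by estimating mixed areas. These last steps apply to every smooth curve in the linear system, which is why they also give Green's conjecture.

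Our argument needs characteristic zero. It leaves open whether \eqref{conj} holds over every field.

In Section~2 we fix notation and state the results that we quote. Section~3 contains the vanishing criterion, which holds on any smooth curve. In Section~4 we study pencils on curves in toric surfaces. We prove \eqref{conj} in Section~5 and Green's conjecture for these curves in Section~6.

\section{Preliminaries}

A \emph{smooth curve} is always projective and irreducible. We write line bundles additively, and we set $\dim\emptyset=-\infty$.

\subsection{Koszul cohomology}
Let $L$ and $B$ be line bundles on a reduced connected projective scheme $Y$, and put $V=H^0(L)$. We denote by $K_{p,1}(Y,B;L)$ the homology of the Koszul complex
\[
\Lambda^{p+1}V\otimes H^0(B)\xrightarrow{\ \partial\ }
\Lambda^{p}V\otimes H^0(B+L)\xrightarrow{\ \partial\ }
\Lambda^{p-1}V\otimes H^0(B+2L).
\]
When $B=\OO_Y$ we write $K_{p,1}(Y,L)$. Let $I_2$ be the kernel of $S^2V\to H^0(2L)$, and let
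\[
\delta\colon\Lambda^pV\otimes V\longrightarrow\Lambda^{p-1}V\otimes S^2V
\]
be the Koszul differential of the symmetric algebra of $V$. An element $\gamma\in\Lambda^pV\otimes V$ is a cycle if and only if $\delta(\gamma)\in\Lambda^{p-1}V\otimes I_2$, and it is a boundary if and only if $\delta(\gamma)=0$.

If $L$ is globally generated on a smooth curve $C$, then duality with the canonical module \cite{Gr} gives
\begin{equation}\label{duality}
K_{p,1}(C,L)^*\cong K_{h^0(L)-2-p,\,1}(C,K_C;L).
\end{equation}

The next lemma is due to Aprodu \cite{Ap02}. We include a proof.

\begin{Lemma}\label{project}
Let $L$ be a globally generated line bundle on a smooth curve $C$, and let $p\geq1$. If $K_{p+1,1}(C,L)\neq0$, then $K_{p,1}(C,L-y)\neq0$ for every $y\in C$.
\end{Lemma}

\begin{proof}
The hyperplanes $V_y=H^0(L-y)$ form a vector bundle on $C$. Hence the dimension of the space of cycles in $\Lambda^pV_y\otimes V_y$ is upper semicontinuous in $y$, while that of the space of boundaries is constant. It suffices to treat a general point $y$.

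Let $\gamma\in\Lambda^{p+1}V\otimes V$ be a cycle with $\delta(\gamma)\neq0$. Let $\iota_y$ be the contraction of the exterior factor with evaluation at $y$. The evaluations span $V^*$, so $\iota_y\delta(\gamma)\neq0$. Choose $s\in V\setminus V_y$ and write $\gamma=\alpha\otimes s+\gamma'$ with $\gamma'\in\Lambda^{p+1}V\otimes V_y$. Evaluating $\partial\gamma=0$ at $y$ gives $\iota_y\alpha=0$, that is, $\alpha\in\Lambda^{p+1}V_y$. After subtracting $\partial(s\wedge\alpha)$ we may thus assume that $\gamma\in\Lambda^{p+1}V\otimes V_y$. Then $\iota_y\gamma\in\Lambda^pV_y\otimes V_y$ is a cycle, and $\delta(\iota_y\gamma)=-\iota_y\delta(\gamma)\neq0$.
\end{proof}

\subsection{Polygons and toric surfaces}
Let $g$ and $b$ be the numbers of interior and of boundary lattice points of $\Delta$, and put $v=2\area(\Delta)$. Pick's formula and the inequality of Fejes T\'oth and Makai \cite{FM} read
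\begin{equation}\label{pick}
v=2g+b-2=2N-b-2,\qquad v\geq\tfrac34w^2.
\end{equation}

For $u\in\RR^2$, let $\|u\|$ be the difference between the maximum and the minimum of $\det(u,\cdot)$ on $\Delta$. This is a norm, and its minimum on $\ZZ^2\setminus\{0\}$ is $w$. For a lattice segment or lattice polygon $Q$, we put
\begin{gather*}
n(Q)=|Q\cap\ZZ^2|,\qquad \nu(Q)=2\area(Q),\\
\mu(Q)=\area(Q+\Delta)-\area(Q)-\area(\Delta).
\end{gather*}
The mixed area $\mu$ is translation invariant, monotone under inclusion and additive under Minkowski sums. Moreover,
\begin{equation}\label{minkowski}
\mu([0,u])=\|u\|,\qquad \mu(Q)^2\geq\nu(Q)\,v.
\end{equation}

\begin{Definition}
We call $\Delta$ \emph{planar} if it is contained in a polygon equivalent to $(w+1)\Sigma$.
\end{Definition}

If $Q\cong\Sigma$, then $\Delta$ lies in a lattice translate of $\mu(Q)Q$. Consequently,
\begin{equation}\label{nonplanar}
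\mu(Q)\geq w+2\quad\text{if $Q\cong\Sigma$ and $\Delta$ is not planar.}
\end{equation}
We also use two standard classification results; see \cite{Ca,CC12}. A lattice polygon without interior lattice points has lattice width $1$ or is equivalent to $2\Sigma$. A lattice polygon with one or two interior lattice points has lattice width $2$ or is equivalent to $3\Sigma$.

For toric geometry we refer to \cite{Fu}. Let $X$ be a smooth projective toric surface whose fan refines the normal fan of $\Delta$, and let $L$ be the line bundle of $\Delta$. Every nef line bundle $P\neq\OO_X$ is globally generated and is the line bundle of a lattice segment or polygon $Q$. We have
\[
h^0(P)=n(Q),\qquad P^2=\nu(Q),\qquad P\cdot L=\mu(Q),\qquad L^2=v.
\]

A general $C\in|L|$ is a smooth curve of genus $g$. It meets the toric boundary in a reduced divisor $D$ of degree $b$, which contains no torus-fixed point. Each edge of $\Delta$ contributes as many points as its lattice length. Adjunction gives $L|_C=K_C+D$, and $h^0(K_C+D)=N-1$. Since $H^1(X,qL)=0$ for $q\geq0$, the section ring of $L|_C$ is the quotient of $\CC[\Delta]$ by a linear form. Therefore
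\begin{equation}\label{lefschetz}
\beta_{p,p+1}(\CC[\Delta])=\dim K_{p,1}(C,K_C+D).
\end{equation}

\subsection{Known vanishing theorems}

\begin{Theorem}[\cite{CCDL1,CCDL2}]\label{small}
$\mathrm{(1)}$ Let $\Delta\not\cong\Sigma,\Upsilon$. Then $\ell(\Delta)$ is at least the right-hand side of \eqref{conj}, with equality if $N\leq32$ or $w\leq6$.

$\mathrm{(2)}$ Green's conjecture holds for every smooth curve of Clifford index at most $6$ on a toric surface.
\end{Theorem}

\begin{Theorem}[\cite{NP}]\label{niupark}
Let $C$ be a smooth curve of genus $g\geq2$ and $L$ a line bundle with $\deg L\geq2g+\gon(C)$. Then $K_{p,1}(C,L)=0$ for $p\geq h^0(L)-\gon(C)$.
\end{Theorem}

\begin{Theorem}[\cite{HR}, \cite{Vo}, {\cite[Proposition~7]{Ap05}}]\label{hrv}
Let $Y$ be a stable curve of arithmetic genus $2k+1\geq5$ with $\omega_Y$ very ample. If $K_{k,1}(Y,\omega_Y)\neq0$, then $Y$ is a limit of smooth curves that carry a pencil of degree $k+1$.
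\end{Theorem}

We will apply Theorem~\ref{hrv} to a reducible curve, so we recall how the singular case follows from the smooth one. In the deformation space of $Y$, the locus $K_{k,1}\neq0$ is where a map between vector bundles of equal rank degenerates. It is therefore a divisor. As $Y$ has no separating node, the general point of each boundary component is a general irreducible one-nodal curve. Such a curve has $K_{k,1}=0$, by Voisin's theorem applied to nodal hyperplane sections of a general K3 surface. Hence smooth curves are dense in the divisor.

\begin{Theorem}[{\cite[Theorem~2]{Ap05}}]\label{growth}
Let $C$ be a smooth curve of genus $g$ and gonality $w$, where $3\leq w\leq g/2+1$. If $\dim W^1_e(C)\leq e-w$ for $w\leq e\leq g-w+2$, then $\Cliff(C)=w-2$ and $C$ satisfies Green's conjecture.
\end{Theorem}

\section{Bounded pairs and a vanishing criterion}

In this section $C$ is any smooth curve of genus $g$, and $w\geq4$ is an integer. The divisor $\Theta$ is either zero or a sum of three distinct points of $C$. We put $\varepsilon=0$ in the first case and $\varepsilon=1$ in the second, and we consider the closed sets
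\[
W_e(\Theta)=\{A\in\Pic^e(C)\mid h^0(A)\geq2,\ h^0(A-\Theta)\geq1\}.
\]
Thus $W_e(0)=W^1_e(C)$.

\begin{Definition}\label{bounded}
The pair $(C,\Theta)$ is \emph{$w$-bounded} if
\[
\dim W_e(\Theta)\leq e-w-\varepsilon\qquad\text{for all }e\leq g-w+2+\varepsilon.
\]
We say that $C$ is \emph{$w$-bounded} if $(C,0)$ is.
\end{Definition}

For $\Theta=0$ this is the linear growth condition of Theorem~\ref{growth}, together with the inequality $\gon(C)\geq w$.

\begin{Lemma}\label{subtract}
Let $T\subset\Pic^e(C)$ be closed and irreducible with $\dim T<g$. Then $\{A-p\mid A\in T,\ p\in C\}$ is closed and irreducible of dimension $\dim T+1$.
\end{Lemma}

\begin{proof}
The set is the image of $T\times C$. If it had dimension $\dim T$, the translate $T-p$ would not depend on $p$. Then $T$ would be stable under all differences $p-q$. These generate $\Pic^0(C)$, contrary to $\dim T<g$.
\end{proof}

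\subsection{The criterion}
We first pass from line bundles to pencils that need not be complete.

\begin{Lemma}\label{pencils}
Let $\Theta\neq0$, and suppose that $C$ and $(C,\Theta)$ are $w$-bounded. Let $\mathcal G$ be an irreducible variety of base point free pencils of degree $e$ on $C$.

$\mathrm{(1)}$ If $e\leq g-w+2$, then $\dim\mathcal G\leq e-w$.

$\mathrm{(2)}$ If $e\leq g-w+3$ and every pencil in $\mathcal G$ has $\Theta$ in one fibre, then $\dim\mathcal G\leq e-w-1$.
\end{Lemma}

\begin{proof}
Let $T$ be the closure of the image of $\mathcal G$ in $\Pic^e(C)$. Put $s=\dim T$, and let $h^0(A)=a+1$ for general $A\in T$. Then
\begin{equation}\label{grass}
\dim\mathcal G\leq s+2(a-1).
\end{equation}
Since $e\leq g-1$, a family of effective line bundles of degree at most $e$ has dimension less than $g$. Applying Lemma~\ref{subtract} $a-1$ times, we obtain $T'\subset W^1_{e-a+1}(C)$ of dimension $s+a-1$. If $e-a+1\leq g-w+2$, the boundedness of $C$ gives
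\begin{equation}\label{grass2}
s+2(a-1)\leq e-w.
\end{equation}
This proves (1).

In (2) we have $1\leq h^0(A-\Theta)\leq a$ for general $A\in T$. If $h^0(A-\Theta)=a$, then $T'\subset W_{e-a+1}(\Theta)$, and the boundedness of $(C,\Theta)$ gives $s+2(a-1)\leq e-w-1$. If $h^0(A-\Theta)<a$, then $a\geq2$, so \eqref{grass2} holds. In this case a general two-dimensional subspace of $H^0(A)$ meets $H^0(A-\Theta)$ trivially, so \eqref{grass} is strict.
\end{proof}

\begin{Proposition}\label{criterion}
Let $\Theta\neq0$ and $g\geq2w-3$. If $C$ and $(C,\Theta)$ are $w$-bounded, then
\[
K_{g-w+2,1}(C,K_C+\Theta)=0.
\]
\end{Proposition}

\begin{proof}
Put $k=g-w+2$ and $m=g-2w+3$, and suppose that $K_{k,1}(C,K_C+\Theta)\neq0$. Choose $m$ general pairs of points $(p_i,q_i)$ on $C$, and let $C'$ be the nodal curve obtained by identifying each $p_i$ with $q_i$. Let $Y$ be the union of $C'$ and a curve $E\cong\PP^1$ meeting it at the three points of $\Theta$. Then $Y$ is stable of arithmetic genus $g+m+2=2k+1$.

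Restriction identifies $H^0(\omega_Y)$ with $H^0(\omega_{C'}+\Theta)$. The line bundle $\omega_{C'}+\Theta$ has degree $2p_a(C')+1$, so it embeds $C'$. Since $\omega_Y|_E=\OO(1)$, the curve $E$ is mapped isomorphically onto the line spanned by $\Theta$. The scheme-theoretic intersection of this line with $C'$ is $\Theta$, because $\omega_{C'}$ is globally generated. Hence $\omega_Y$ is very ample.

The space $V=H^0(K_C+\Theta)$ is a subspace of $H^0(\omega_Y)$. A quadric in $S^2V$ that vanishes on $C$ vanishes at three points of the line $E$, and hence on all of $Y$. So a cycle $\gamma\in\Lambda^kV\otimes V$ for $C$ with $\delta(\gamma)\neq0$ is also a cycle for $Y$, and it is not a boundary. Thus $K_{k,1}(Y,\omega_Y)\neq0$.

By Theorem~\ref{hrv} and the theory of admissible covers \cite{HM}, there is a nodal curve $\widetilde Y$ with stable model $\pi\colon\widetilde Y\to Y$ and a finite map of degree $k+1$ from $\widetilde Y$ onto a tree of projective lines. Contract this tree onto the line dominated by the component corresponding to $C$. We obtain a morphism $\phi\colon\widetilde Y\to\PP^1$ of total degree $k+1$, which induces a nonconstant map $f\colon C\to\PP^1$. Let $e=\deg f$, and let $j$ be the number of indices $i$ with $f(p_i)=f(q_i)$.

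The preimages under $\pi$ of the $m$ nodes of $C'$ and of the curve $E$ are connected and pairwise disjoint. If $f(p_i)\neq f(q_i)$, then $\phi$ has positive degree on the preimage of the $i$th node. If $f$ is not constant on $\Theta$, then $\phi$ has positive degree on $\pi^{-1}(E)$. Hence $e+m-j\leq k+1$, and the inequality is strict unless $f$ is constant on $\Theta$. Since $k+1-m=w$, one of the following holds:
\begin{enumerate}
\item[(a)] $e\leq g-w+2$ and $j\geq e-w+1$;
\item[(b)] $f$ is constant on $\Theta$, $e\leq g-w+3$ and $j\geq e-w$.
\end{enumerate}
Let $\mathcal G$ be the variety of all base point free pencils of degree $e$ in case (a), and of all those with $\Theta$ in one fibre in case (b). It is nonempty, and $\dim\mathcal G<j$ by Lemma~\ref{pencils}. The $j$-tuples of pairs of points that are identified by some member of $\mathcal G$ form a subset of $C^{2j}$ of dimension at most $\dim\mathcal G+j<2j$. Only finitely many such subsets occur, and they do not depend on the points $p_i,q_i$. This contradicts the generality of these points.
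\end{proof}

\subsection{Reduction to pencils of low degree}
The following estimate is a variant of the arguments behind the dimension theorems of Martens, Mumford and Keem \cite[Chapter~IV]{ACGH}. For $\Theta=0$, bounds of this kind go back to Coppens; see \cite{CKM}.

\begin{Lemma}\label{tangent}
Let $T\subset W_e(\Theta)$ be irreducible and locally closed of dimension $s$. Suppose that every $A\in T$ is base point free with $h^0(A)=2$. For general $A\in T$, put $u=h^0(K_C+\Theta-2A)$. Then

$\mathrm{(1)}$ $u\geq s+g-2e+2+2\varepsilon$;

$\mathrm{(2)}$ if $u\geq1$, then $2s\leq e-2$.
\end{Lemma}

\begin{proof}
Put $B=2A-\Theta$, and note that $h^0(A-\Theta)=2-\varepsilon$. After shrinking $T$, we may assume that $T$ is smooth and that $h^0(B)$ is constant on it. Let $\tau\subset H^1(\OO_C)=H^0(K_C)^*$ be the tangent space of $T$ at $A$. The families $\{A-\Theta\}$ and $\{2A-\Theta\}$ also have tangent directions $\tau$. By the description of the tangent spaces of Brill--Noether loci \cite[Chapter~IV, \S4]{ACGH}, $\tau$ annihilates the image of
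\[
H^0(F)\otimes H^0(K_C-F)\longrightarrow H^0(K_C)
\]
for $F=A$, $A-\Theta$ and $B$. In particular, it annihilates $H^0(K_C-G)$ whenever $G$ is an effective divisor in $|A|$, $|A-\Theta|$ or $|K_C-B|$.

(1) Choose $G\in|A-\Theta|$ and a divisor $\Gamma\in|A|$ disjoint from $G$. By Riemann--Roch,
\[
h^0(K_C-\Gamma)=g+1-e,\qquad h^0(K_C-G)=g+1-e+2\varepsilon.
\]
The two spaces intersect in $H^0(K_C-\Gamma-G)$, which has dimension $u$. Their sum has dimension at most $g-s$, and (1) follows.

(2) By (1) and Riemann--Roch, $h^0(B)=u+2e-3\varepsilon-g+1\geq s+3-\varepsilon$. Now choose $G\in|K_C-B|$ and $\Gamma\in|A|$ disjoint from $G$. Then $h^0(K_C-G)=h^0(B)$ and $h^0(K_C-G-\Gamma)=h^0(A-\Theta)$. Therefore
\[
g-s\geq(s+3-\varepsilon)+(g+1-e)-(2-\varepsilon)=g+s-e+2. \qedhere
\]
\end{proof}

\begin{Proposition}\label{low}
Suppose that $(C,\Theta)$ is not $w$-bounded. If $\Theta\neq0$, suppose also that $C$ is $w$-bounded and that $g\geq3w-4$. Then, for some $e\leq2w-3$, there is a nonempty irreducible locally closed set $T\subset W_e(\Theta)$ with
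\[
\dim T\geq e-w+1-\varepsilon
\]
such that every $A\in T$ is base point free with $h^0(A)=2$.
\end{Proposition}

\begin{proof}
Let $e\leq g-w+2+\varepsilon$ be the smallest degree in which the inequality of Definition~\ref{bounded} fails. Let $T$ be a component of $W_e(\Theta)$ of dimension $s\geq e-w+1-\varepsilon$, and let $A\in T$ be general.

In either case we have $\dim W^1_{e-1}(C)\leq e-1-w<s$. For $\Theta=0$ this holds by the minimality of $e$, and for $\Theta\neq0$ it holds because $C$ is $w$-bounded. So no translate $T-p$ lies in $W^1_{e-1}(C)$. It follows that $h^0(A)=2$ and that no point of $\Theta$ is a base point of $A$. If $A$ had a base point $p$ outside $\Theta$, then $A-p\in W_{e-1}(\Theta)$. This would give $\dim W_{e-1}(\Theta)\geq s-1$, contrary to the minimality of $e$.

We may thus shrink $T$ and apply Lemma~\ref{tangent}. Part (1) gives
\[
u\geq g-e-w+3+\varepsilon\geq1,
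\]
and part (2) then gives $2(e-w+1-\varepsilon)\leq 2s\leq e-2$. Hence $e\leq2w-4+2\varepsilon$.

It remains to exclude the case $\varepsilon=1$, $e=2w-2$. Here $s=w-2$. The line bundles $K_C+\Theta-2A$ form a family of dimension $w-2$ and degree $2g-4w+5$, and they have at least $g-3w+6$ independent sections. Applying Lemma~\ref{subtract} $g-3w+4$ times, we find that $\dim W^1_{g-w+1}(C)\geq g-2w+2$. This contradicts the boundedness of $C$.
\end{proof}

\section{Pencils on curves in toric surfaces}

We return to the notation of Section~2.2. In this section $C\in|L|$ is an arbitrary smooth curve, unless stated otherwise.

\subsection{Extending a pencil to the surface}
The first lemma is a form of Serrano's extension theorem \cite{Se}. The proof by vector bundles is that of Reider and Lazarsfeld; see \cite{La}.

\begin{Lemma}\label{extend}
Let $A$ be a base point free line bundle of degree $e$ on $C$ with $h^0(A)\geq2$ and $4e<v$. Then there is a nef line bundle $P\neq\OO_X$ with the following properties.

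$\mathrm{(1)}$ Its polytope $Q$ satisfies $\nu(Q)<\mu(Q)-\nu(Q)\leq e$.

$\mathrm{(2)}$ The space $U=H^0(X,P)$ restricts injectively to $C$, and there is an effective divisor $Z$ on $C$ with $A=P|_C-Z$ and $\dim U(-Z)\geq2$.
\end{Lemma}

Here $U(-Z)$ is the space of sections in $U$ whose restriction to $C$ vanishes on $Z$.

\begin{proof}
Choose sections $\sigma_1,\sigma_2$ that generate $A$, and let $F$ be the kernel of the surjection $\OO_X^2\to A$. It is a vector bundle of rank two with $c_1(F)=-L$ and $c_2(F)=e$. Since $c_1^2>4c_2$, Bogomolov's theorem \cite{La} gives an exact sequence
\[
0\longrightarrow\OO_X(-P)\longrightarrow F\longrightarrow\OO_X(P-L)\otimes I_\xi\longrightarrow0,
\]
where $\xi$ is finite, $(L-2P)^2>0$, and $(L-2P)\cdot H>0$ for every ample $H$. In particular $P-L$ is not effective, so $U$ restricts injectively to $C$.

The composite $\OO_X(-P)\to\OO_X^2$ is given by two sections $s_1,s_2\in U$. Outside $C$ their common zeros lie in $\xi$, and they do not both vanish on $C$. So they have no common component, and $P$ is nef. On $C$ we have $s_1\sigma_1+s_2\sigma_2=0$. Hence $(s_1,s_2)|_C=\zeta\cdot(\sigma_2,-\sigma_1)$ for a nonzero section $\zeta$ of $P|_C-A$. This shows that $P\neq\OO_X$, and (2) holds for the divisor $Z$ of $\zeta$.

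Comparing second Chern classes gives $P\cdot(L-P)\leq e$, and the Hodge index theorem gives $P\cdot(L-2P)>0$. These are the inequalities in (1).
\end{proof}

The function $t\mapsto\sqrt{tv}-t$ increases on $[0,v/4]$. So \eqref{minkowski} yields
\begin{equation}\label{hodge}
\mu(Q)-\nu(Q)\geq\sqrt{\nu_0v}-\nu_0\qquad\text{whenever }0\leq\nu_0\leq\nu(Q)\leq v/4.
\end{equation}
As a first application we recover the case that we need of the gonality formula of Kawaguchi \cite{Ka} and Castryck--Cools \cite{CC17}.

\begin{Corollary}\label{gonality}
If $\Delta$ is not planar and $w\geq7$, then $\gon(C)=w$.
\end{Corollary}

\begin{proof}
A monomial whose exponent $u$ has $\|u\|=w$ defines a map $C\to\PP^1$ of degree $w$. Suppose that there is one of degree $e<w$. Then $4e<v$ by \eqref{pick}, and Lemma~\ref{extend} gives $Q$ with $\nu(Q)<e$ and $\mu(Q)<2e<2w$. Thus $Q$ contains neither three collinear lattice points nor a lattice parallelogram. It is therefore a primitive segment, a triangle equivalent to $\Sigma$, or a polygon with an interior lattice point. In the last case $\nu(Q)\geq3$. By \eqref{minkowski}, \eqref{nonplanar} and \eqref{hodge}, the number $\mu(Q)-\nu(Q)$ is at least $w$, $w+1$ and $\frac32w-3$, respectively. Each of these exceeds $e$, a contradiction.
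\end{proof}

\subsection{An inequality for mixed areas}
If $w\geq7$ and $v\geq55$, then
\begin{equation}\label{large}
v>4(2w-3)\qquad\text{and}\qquad v>\frac{9w^2}{w+3}.
\end{equation}
Indeed, both right-hand sides are less than $53$ for $w=7,8$. They are less than $61\leq v$ for $w=9$, and less than $\frac34w^2$ for $w\geq10$.

\begin{Lemma}\label{lattice}
Suppose that $\Delta$ is not planar, $w\geq7$ and $v\geq55$. Let $Q$ be a lattice segment or polygon with $\nu(Q)<\mu(Q)-\nu(Q)\leq2w-3$. Then
\[
\mu(Q)-\nu(Q)\geq w+n(Q)-2.
\]
\end{Lemma}

\begin{proof}
We drop $Q$ from the notation and put $c=\mu-\nu$. If $Q$ is a segment, then $c=\mu\geq(n-1)w\geq w+n-2$. So let $Q$ be a polygon.

We claim that $\mu<3w$. Otherwise $c<3w\leq\mu<2c$. The function $t\mapsto t^2/(t-c)$ decreases on $(c,2c]$, so \eqref{minkowski} gives
\[
v\leq\frac{\mu^2}{\mu-c}\leq\frac{9w^2}{3w-c}\leq\frac{9w^2}{w+3},
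\]
contrary to \eqref{large}. It follows that $Q$ contains no Minkowski sum of three lattice segments. In particular:
\begin{enumerate}
\item[$(*)$] no line contains four lattice points of $Q$, and no two parallel lines contain three each.
\end{enumerate}

Next we claim that $n\leq8$. Among nine lattice points there are at least six pairs of points congruent modulo $2$. Each such pair in $Q$ differs by a vector $2u$ with $u\in\ZZ^2$ and $2\|u\|\leq\mu<3w$. By $(*)$, the vectors $u$ are primitive and pairwise nonparallel. Up to sign there are only four nonzero vectors in $(\ZZ/3\ZZ)^2$. After a change of sign, two of them, say $u$ and $u'$, are thus congruent modulo $3$. Then $3w\leq\|u-u'\|\leq\|u\|+\|u'\|<3w$, which is absurd.

\medskip
\noindent\textbf{Case 1.} $Q$ has no interior lattice point.

Here $\nu=n-2$, so we have to show that $\mu\geq w+2n-4$. For $Q\cong\Sigma$ this is \eqref{nonplanar}. For $Q\cong2\Sigma$ we have $\mu\geq2w+4\geq w+8$. Otherwise the lattice points of $Q$ lie on two parallel lines, and $n\in\{4,5\}$ by $(*)$. Then $Q$ contains three collinear lattice points or a lattice parallelogram, so $\mu\geq2w\geq w+6$.

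\medskip
\noindent\textbf{Case 2.} $Q$ has $i\geq1$ interior lattice points.

By Pick's formula, $\nu=n+i-2\geq n-1$. If $n=8$, then $(*)$ shows that $Q$ has lattice width at least $3$. Since $3\Sigma$ has ten lattice points, we then have $i\geq3$ and $\nu\geq9$. Hence $\nu\geq\nu_0$, with $\nu_0$ as in the table below. As $\nu<c<v/4$, inequality \eqref{hodge} applies. Since $c$ is an integer, it suffices to check that
\begin{equation}\label{check}
\nu_0v>(w+n-3+\nu_0)^2.
\end{equation}
\[
\begin{array}{c|ccccc}
n & 4&5&6&7&8\\
\nu_0 & 3&4&5&6&9\\ \hline
55\,\nu_0 & 165&220&275&330&495\\
(8+n-3+\nu_0)^2 & 144&196&256&324&484\\ \hline
\frac34\cdot81\,\nu_0 & 182.25&243&303.75&364.5&546.75\\
(9+n-3+\nu_0)^2 & 169&225&289&361&529
\end{array}
\]
The middle two rows prove \eqref{check} for $w\leq8$. The last two rows prove that $\frac34w^2\nu_0>(w+n-3+\nu_0)^2$ for $w=9$. This inequality persists for larger $w$, and it implies \eqref{check} by \eqref{pick}.
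\end{proof}

\subsection{Boundedness}
We now choose the three boundary points that will be kept.

\begin{Lemma}\label{triple}
Let $C\in|L|$ be general. There is a sum $\Theta\leq D$ of three distinct points that imposes at least two conditions on $H^0(X,P)$ for every nef $P\neq\OO_X$.
\end{Lemma}

\begin{proof}
By Carath\'eodory's theorem, $\Delta$ has three distinct edges whose primitive inner normals $\rho_1,\rho_2,\rho_3$ have $0$ in their convex hull. Let $\Theta$ consist of one point of $D$ from each of these edges.

Let $Q$ be the polytope of $P$, and let $Q_i$ be the face on which $\rho_i$ is minimal. The monomial sections of $P$ that do not vanish at the $i$th point of $\Theta$ are those with exponent in $Q_i$. If $\Theta$ imposed only one condition, we would have $Q_1=Q_2=Q_3$. Fix $q_0$ in this face and a nontrivial relation $\sum c_i\rho_i=0$ with $c_i\geq0$. For $q\in Q$, the numbers $c_i\langle\rho_i,q-q_0\rangle$ are nonnegative and sum to zero. So some $\rho_i$ is constant on $Q$, and the common face is $Q$ itself. Then all three normals are constant on $Q$. They span $\RR^2$, so $Q$ is a point, a contradiction.
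\end{proof}

\begin{Proposition}\label{toricbounded}
Suppose that $\Delta$ is not planar, $w\geq7$ and $v\geq55$.

$\mathrm{(1)}$ Every smooth curve $C\in|L|$ is $w$-bounded.

$\mathrm{(2)}$ If $g\geq3w-4$, and $C$ and $\Theta$ are as in Lemma~\ref{triple}, then $(C,\Theta)$ is $w$-bounded.
\end{Proposition}

\begin{proof}
The same argument proves first (1), with $\Theta=0$, and then (2). Suppose that the assertion fails, and let $e\leq2w-3$ and $T$ be as in Proposition~\ref{low}. Put $s=\dim T$. By \eqref{large}, Lemma~\ref{extend} applies to every $A\in T$.

For a line bundle $P$ as in that lemma, put $z=P\cdot L-e$. In the symmetric product $C_z$, consider the closed set
\[
\mathcal Z_P=\{Z\in C_z\mid\dim U(-Z)\geq2\}.
\]
Its image under $Z\mapsto P|_C-Z$ is closed in $\Pic^e(C)$. Countably many of these images cover $T$, so one of them contains $T$. Fix this $P$, with polytope $Q$, and an irreducible closed set $\mathcal Z\subset\mathcal Z_P$ that maps onto the closure of $T$.

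The divisors $p+C_{z-1}$ are ample on $C_z$, and $\dim\mathcal Z\geq s$. Hence, for general points $p_1,\dots,p_s\in C$, some $Z\in\mathcal Z$ contains $p_1+\dots+p_s$. General points impose independent conditions on $U$, so
\[
s\leq\dim U-2=n(Q)-2.
\]

Suppose now that $\Theta\neq0$. For general $Z\in\mathcal Z$, the space $U(-Z)$ is all of $H^0(P|_C-Z)$, as the latter has dimension two. So $U(-Z-\Theta)\neq0$ for general $Z\in\mathcal Z$, and hence for every $Z\in\mathcal Z$. Using the general points again, together with Lemma~\ref{triple}, we get
\[
s\leq\dim U(-\Theta)-1\leq n(Q)-3.
\]

In both cases $s\leq n(Q)-2-\varepsilon$. Therefore
\[
\mu(Q)-\nu(Q)\leq e\leq s+w-1+\varepsilon\leq w+n(Q)-3,
\]
which contradicts Lemma~\ref{lattice}.
\end{proof}

\section{Betti numbers of toric surfaces}

\subsection{Planar polygons}
Planar polygons need a separate argument, because their curves are not $w$-bounded.

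Let $\Delta$ be planar with $w\geq7$. We may assume that $\Delta\subset d\Sigma$ and that $\Delta$ touches all three sides of $d\Sigma$, where $d\in\{w,w+1\}$. We use barycentric coordinates $(a_0,a_1,a_2)$ with $a_0+a_1+a_2=d$. Each $a_i$ takes a value at least $w$ at some vertex of $\Delta$. In particular, $d=w$ if and only if $\Delta=d\Sigma$. We may also assume that the fan of $X$ refines that of $\PP^2$.

\begin{Lemma}\label{plane}
$\mathrm{(1)}$ Every smooth curve $C\in|L|$ maps isomorphically onto a smooth plane curve of degree $d$.

$\mathrm{(2)}$ If $C$ is general and $D$ is contained in a line, then $\Delta\cong\Upsilon_{d-2}$ and $D$ is a full line section of $C$.
\end{Lemma}

\begin{proof}
(1) Let $F(x_0,x_1,x_2)$ be the form of degree $d$ that defines the image of $C$. The map $X\to\PP^2$ is an isomorphism outside the three coordinate points. For each $i$, the form $F$ has a monomial of degree at least $d-1$ in $x_i$. So the image has multiplicity at most one at each coordinate point.

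(2) The divisor $D$ is the set of points of $C$ on the coordinate triangle. Suppose first that it lies on a line other than the coordinate lines. Then $C$ meets each coordinate line in a single point. As $F$ is general, its zeros on a coordinate line are simple outside the coordinate points. Hence each side of $d\Sigma$ meets $\Delta$ in exactly one point, which is a vertex of $d\Sigma$. This is impossible, since there are three sides and each vertex lies on two of them.

So we may assume that $D$ lies on the line $x_0=0$. Then the restrictions of $F$ to $x_1=0$ and to $x_2=0$ are multiples of $x_0^d$. Thus $(d,0,0)\in\Delta$, and all other lattice points of $\Delta$ satisfy $a_1,a_2\geq1$. Since $a_1$ and $a_2$ take values at least $d-1$ on $\Delta$, we obtain
\[
\Delta=\conv\{(d,0,0),(0,d-1,1),(0,1,d-1)\}\cong\Upsilon_{d-2}.
\]
This polygon has $d$ boundary lattice points, so $\deg D=d$.
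\end{proof}

For plane curves we can compute directly with the canonical module, by the usual regularity argument for kernel bundles.

\begin{Proposition}\label{planar}
Let $\Delta$ be planar with $w\geq7$. Then $\ell(\Delta)$ is at most the right-hand side of \eqref{conj}.
\end{Proposition}

\begin{proof}
Let $C\subset\PP^2$ be a general member of $|L|$, and put $L_C=K_C+D$ and $V=H^0(L_C)$. Let $M$ be the kernel of $V\otimes\OO_C\to L_C$, and let $\widetilde M$ be the kernel of $V\otimes\OO_{\PP^2}\to L_C$. Locally, $V\otimes\OO_{\PP^2}$ has a frame $e_0,e_1,\dots$ such that $he_0,e_1,\dots$ is a frame of $\widetilde M$, where $h$ is an equation of $C$. Hence $\widetilde M$ is locally free, and the Koszul differential gives exact sequences
\[
0\longrightarrow\Lambda^{j+1}\widetilde M\longrightarrow\Lambda^{j+1}V\otimes\OO_{\PP^2}\longrightarrow\Lambda^jM\otimes L_C\longrightarrow0.
\]
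Twist by $\OO(d-3)$ and take sections. Since $H^0(\OO_{\PP^2}(d-3))=H^0(K_C)$, the cokernel on the right is $K_{j,1}(C,K_C;L_C)$. By \eqref{duality} and \eqref{lefschetz},
\begin{equation}\label{planebetti}
\beta_{p,p+1}(\CC[\Delta])=h^1\bigl(\PP^2,(\Lambda^{N-2-p}\widetilde M)(d-3)\bigr).
\end{equation}
We use that, in characteristic zero, the $j$th exterior power of a $1$-regular vector bundle on $\PP^2$ is $j$-regular \cite[Section~1.8]{PAG}.

Suppose that $D$ is not contained in a line. Then $H^1(\widetilde M)=0$ and
\[
H^2(\widetilde M(-1))=H^1(L_C(-1))=H^0(\OO_C(1)-D)^*=0.
\]
So $\widetilde M$ is $1$-regular, and \eqref{planebetti} vanishes for $p=N-d$. This gives $\ell(\Delta)\leq N-w-1$ if $\Delta=d\Sigma$, and $\ell(\Delta)\leq N-w-2$ otherwise.

Suppose that $D$ is contained in a line. By Lemma~\ref{plane}, we have $\Delta\cong\Upsilon_{d-2}$, $d=w+1$ and $L_C=\OO_C(d-2)$. There is an exact sequence
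\[
0\longrightarrow M'\longrightarrow\widetilde M\longrightarrow\OO_{\PP^2}(-2)\longrightarrow0,
\]
where $M'$ is the kernel of $V\otimes\OO_{\PP^2}\to\OO_{\PP^2}(d-2)$. The bundle $M'$ is $1$-regular, so $\Lambda^j\widetilde M$ is $(j+1)$-regular. Hence \eqref{planebetti} vanishes for $p=N-d+1$, and $\ell(\Delta)\leq N-w-1$.
\end{proof}

\subsection{The general case}
We can now prove our first main result.

\begin{Theorem}\label{main1}
Let $\Delta\not\cong\Sigma,\Upsilon$ be a lattice polygon with $N$ lattice points and lattice width $w$. Then
\[
\beta_{p,p+1}(\CC[\Delta])\neq0\quad\Longleftrightarrow\quad1\leq p\leq N-w-2,
\]
unless $\Delta$ is equivalent to $d\Sigma$ or $\Upsilon_d$ for some $d\geq2$, or to $2\Upsilon$. In those cases the range is $1\leq p\leq N-w-1$.
\end{Theorem}

\begin{proof}
By Theorem~\ref{small}(1), only the vanishing has to be proved, and we may assume that $w\geq7$ and $N\geq33$. By Proposition~\ref{planar}, we may also assume that $\Delta$ is not planar. Let $C\in|L|$ be general. In view of \eqref{lefschetz}, it suffices to show that
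\begin{equation}\label{goal}
K_{N-w-1,1}(C,K_C+D)=0.
\end{equation}

We have $\gon(C)=w$ by Corollary~\ref{gonality}. If $b\geq w+2$, then $\deg(K_C+D)\geq2g+w$, and \eqref{goal} follows from Theorem~\ref{niupark}.

Let $b\leq w+1$. By \eqref{pick}, we have $v=2N-b-2\geq55$ if $w\leq8$, and $v\geq61$ if $w\geq9$. Moreover, \eqref{large} gives
\[
g=\frac{v-b+2}{2}>\frac{7w-11}{2}\geq3w-4.
\]
Choose $\Theta\leq D$ as in Lemma~\ref{triple}. Propositions~\ref{toricbounded} and~\ref{criterion} show that $K_{g-w+2,1}(C,K_C+\Theta)=0$.

If \eqref{goal} failed, we could remove the $b-3$ points of $D-\Theta$ one at a time by Lemma~\ref{project}. All line bundles that occur have degree greater than $2g$, so they are globally generated. Since $N-w-1-(b-3)=g-w+2$, this would contradict the vanishing just obtained.
\end{proof}

The canonical module $\omega$ of $\CC[\Delta]$ is spanned by the monomials in the interior of the cone over $\Delta$. Its resolution is dual to that of $\CC[\Delta]$, so that $\beta_{j,j+2}(\omega)=\beta_{N-3-j,N-2-j}(\CC[\Delta])$. Theorem~\ref{main1} therefore has the following consequence.

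\begin{Corollary}
Suppose that $w\geq2$ and that $\Delta$ is not equivalent to $d\Sigma$, $\Upsilon_d$ or $2\Upsilon$ for any $d\geq1$. Then $\omega$ is generated in degree one. Its minimal free resolution is linear up to homological degree $w-2$, and it is not linear in homological degree $w-1$.
\end{Corollary}

\begin{Example}\label{ex1}
Let $\Delta=\conv\{(0,0),(9,4),(5,9)\}$. Here
\[
N=33,\qquad b=3,\qquad g=30,\qquad w=9,
\]
so neither Theorem~\ref{small} nor Theorem~\ref{niupark} determines $\ell(\Delta)$. Theorem~\ref{main1} gives $\ell(\Delta)=22$.

The inner normals of $\Delta$ are $(-4,9)$, $(-5,-4)$ and $(9,-5)$. The monomials $x$, $y$ and $xy$ define maps of degree $9$ on $C$, and their values at the three points of $D$ are
\[
(\infty,\infty,0),\qquad(0,\infty,\infty),\qquad(0,\infty,0).
\]
Thus any two points $p,q$ of $D$ lie in a fibre of a pencil $A$ of degree $9$, and $h^0(K_C+p+q-A)\geq23$. The nonvanishing theorem of Green and Lazarsfeld \cite[Appendix]{Gr} then gives $K_{22,1}(C,K_C+p+q)\neq0$. So Lemma~\ref{project} cannot reduce the vanishing of $K_{23,1}(C,K_C+D)$ to a statement about two of the boundary points.
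\end{Example}

\section{Betti numbers of curves on toric surfaces}

Proposition~\ref{toricbounded}(1) requires no generality of the curve. This leads to our second main result.

\begin{Theorem}\label{main2}
Let $C$ be a smooth curve of genus $g\geq4$ on a projective toric surface. Then $C$ satisfies Green's conjecture:
\[
K_{p,1}(C,K_C)=0\qquad\text{for all }p\geq g-\Cliff(C)-1.
\]
\end{Theorem}

\begin{proof}
Since $g>0$, the curve meets the dense torus, where it is defined by a Laurent polynomial with a two-dimensional Newton polygon $\Delta$. Refining the fan replaces $C$ by an isomorphic strict transform. We may therefore assume that the surface is $X$ and that $C\in|L|$, as in Section~2.2.

By Theorem~\ref{small}(2), we may assume that $\Cliff(C)\geq7$. Then
\[
w\geq\gon(C)\geq\Cliff(C)+2\geq9,
\]
and $v\geq61$ by \eqref{pick}. If $\Delta$ is planar, then $C$ is a smooth plane curve by Lemma~\ref{plane}(1), and the result is due to Loose \cite{Lo}.

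Suppose that $\Delta$ is not planar. Then $\gon(C)=w$ by Corollary~\ref{gonality}, so $g\geq2w-3$ by Brill--Noether theory. If $g=2w-3$, then $C$ has odd genus and maximal gonality, and the result is the smooth case of Theorem~\ref{hrv}. If $g\geq2w-2$, then Theorem~\ref{growth} applies, because $C$ is $w$-bounded by Proposition~\ref{toricbounded}(1).
\end{proof}

\begin{Example}
Let $\Delta=\conv\{(0,0),(11,5),(6,11)\}$, so that $g=45$ and $w=11$. This polygon is not planar: it is not a multiple of a unimodular triangle, and a smooth plane curve of degree $12$ has genus $55$. Every smooth curve $C\in|L|$ therefore has Clifford index $9$, and $K_{p,1}(C,K_C)\neq0$ exactly for $1\leq p\leq34$.
\end{Example}

\end{document}
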